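\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\Sigma}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hitchin}{Hitchin}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{teoD}{Theorem D}
\newtheorem*{teoE}{Theorem E}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
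\newtheorem{ex}[teo]{Example}

\title[Discrete surface groups over local fields]{Discrete surface groups over non-Archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the fundamental group of a closed hyperbolic surface is a discrete, undistorted subgroup of $\SL(11,k)$ for every non-Archimedean local field $k$, and that such embeddings contain an open set of representations. In larger dimension the same holds for every cubulated hyperbolic group, and so for closed hyperbolic $3$-manifold groups. We deduce that a dense set of Hitchin representations of dimension $\geq17$ is also $p$-adically discrete, and that every $p$-adic lattice of type $B_n$, $n\geq7$, contains a surface group. We also show that Sullivan's stability theorem fails for free subgroups of $\SO(5,2)$.
\end{abstract}

\maketitle
\tableofcontents

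\section{Introduction}

Fix a closed orientable surface $\E$ of genus $g\geq2$ and a local field $k$, with absolute value $|\ |$. For a matrix $M$ over $k$ write $\|M\|$ for the largest absolute value of an entry, and $\lambda_1(M)$ for the logarithm of the spectral radius. A representation $\rho:\G\to\GL(d,k)$ of a finitely generated group is \emph{undistorted} if there are $c,C>0$ such that
$$\log\|\rho(\g)\|+\log\|\rho(\g)^{-1}\|\geq c|\g|-C$$
for all $\g\in\G$, where $|\g|$ is a word length. Such a representation has finite kernel, and its image is discrete in $\GL(d,k)$ and in $\PGL(d,k)$.

For $k=\R$, undistorted representations of $\pi_1\E$ come in open sets. Labourie \cite{labourie} proved that the \emph{Hitchin component} $\Hitchin(\E,d)$, made of the deformations in $\PSL(d,\R)$ of the irreducible Fuchsian representations, consists of Anosov representations. Their eigenvalues grow in a constrained way. Potrie and Sambarino \cite{PS} showed that each simple root has entropy one on the whole component, and deduced that deforming a Fuchsian representation can only lower the critical exponent. In rank one the opposite happens, and they trace the difference to the several directions in which a matrix can grow in higher rank.

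This paper studies the contrast between rank one and higher rank when $k$ is non-Archimedean, for instance $\Q_p$ or $\F_p(\!(u)\!)$. In rank one there are no discrete surface groups at all: a discrete torsion-free subgroup acts freely on a tree, so it is free (Ihara \cite{ihara}). In any rank there are no Anosov representations of $\pi_1\E$, since a boundary map would embed a circle in a totally disconnected flag variety. To our knowledge, it was not known whether $\pi_1\E$ embeds discretely in some $\GL(d,k)$, nor whether it acts properly on some locally finite Euclidean building. Fisher, Larsen, Spatzier and Stover \cite{FLSS} raised this problem for products of trees, and approached it through representations in positive characteristic. Our main result is the following.

\begin{teoA}
Let $k$ be a non-Archimedean local field and let $d\geq11$. There is a non-empty open subset of $\hom(\pi_1\E,\SL(d,k))$ consisting of faithful, undistorted representations.
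\end{teoA}

In particular $\pi_1\E$ acts freely and properly, with quasi-isometrically embedded orbits, on the Bruhat--Tits building of $\SL(11,k)$.

Surfaces play no special role, and the spectral radii can be prescribed. If $Z$ is a $\mathrm{CAT}(0)$ cube complex, let $d_Z$ be the distance in its $1$-skeleton and let $o$ be a vertex.

\begin{teo}\label{teo:cubes}
Let $\G$ be a hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $Z$. There is a faithful representation $\rho:\G\to\GL(d,\Z[t])$, for some $d$, with the following property. Let $k$ be a non-Archimedean local field, let $\tau\in k$ with $|\tau|>1$, and let $\rho_\tau$ be the evaluation of $\rho$ at $t=\tau$. Then every $\eta:\G\to\GL(d,k)$ close enough to $\rho_\tau$ satisfies
$$\log\|\eta(\g)\|=2\log|\tau|\cdot d_Z(o,\g o)+O(1).$$
In particular $\eta$ is undistorted, and $\lambda_1(\eta(\g))=2\log|\tau|\lim_n d_Z(o,\g^no)/n$.
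\end{teo}

By Kahn--Markovic \cite{KM} and Bergeron--Wise \cite{BW}, this applies to the fundamental group of every closed hyperbolic $3$-manifold.

We do not know the smallest possible $d$ in Theorem A. The question of \cite{FLSS} for products of locally finite trees is not settled here.

\subsection{Proof of Theorem A: right-angled reflections}

A finite simple graph with vertex set $S$ defines a \emph{right-angled Coxeter group}
$$W=\langle S\mid s^2=1,\ ss'=s's\textrm{ if $s$ and $s'$ are adjacent}\rangle.$$
Let $|w|$ be the word length of $w\in W$ with respect to $S$. A \emph{clique} is a set of pairwise adjacent vertices, possibly empty. All our non-Archimedean results come from the following exact formula.

\begin{teoB}
Let $W$ be a right-angled Coxeter group whose graph has $d$ cliques. There is a representation $\rho:W\to\GL(d,\Z[t])$ such that
$$\|\rho_\tau(w)\|=|\tau|^{|w|}$$
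for every $w\in W$, every non-Archimedean local field $k$ and every $\tau\in k$ with $|\tau|>1$.
\end{teoB}

The second ingredient is Proposition \ref{prop:open}. It says that a formula of this kind survives small deformations of a finite index subgroup, including those that do not extend to $W$.

\begin{proof}[Proof of Theorem A]
Let $W_5$ be generated by the reflections $s_1,\ldots,s_5$ in the consecutive sides of a right-angled hyperbolic pentagon. Its graph is a $5$-cycle, which has $1+5+5=11$ cliques.

Send $s_1,\ldots,s_5$ to $e_1,e_2,e_1,e_2,e_3$ in $(\Z/2)^3$. This morphism is injective on the stabilizers of the vertices of the pentagon, so its kernel is torsion-free. The kernel has index $8$ and its elements have even length. The pentagon has orbifold Euler characteristic $-1/4$, so the kernel is the group of the closed orientable surface of genus $2$. Since $\E$ covers this surface, we can fix an embedding
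\begin{equation}\label{eq:pentagon}
\pi_1\E\subset W_5
\end{equation}
of finite index, by elements of even length.

Choose $\tau\in k$ with $|\tau|>1$ and apply Theorem B to $W_5$. Each $\rho(s_i)$ has determinant $-1$ (Example \ref{ex:pentagon}), so $\rho_\tau(\pi_1\E)\subset\SL(11,k)$. Add a trivial summand of dimension $d-11$, which changes no norm. Proposition \ref{prop:open}, applied to the Cayley graph of $W_5$, gives a neighborhood $U$ of the resulting representation such that
\begin{equation}\label{eq:U}
\|\eta(\g)\|=|\tau|^{|\g|}\qquad\textrm{for all }\eta\in U\textrm{ and }\g\in\pi_1\E.
\end{equation}
Every $\eta\in U$ is therefore faithful and undistorted.
\end{proof}

The growth series of $W_5$ is $(1+x)^2/(1-3x+x^2)$, see \cite[Chapter 17]{davis}. Equation (\ref{eq:U}) thus gives a non-Archimedean counterpart of the constant entropies of \cite[Theorem B]{PS}.

\begin{cor}
For every $\eta\in U$ one has
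$$\lim_{s\to\infty}\frac{\log\#\{\g\in\pi_1\E:\log\|\eta(\g)\|\leq s\}}s=\frac1{\log|\tau|}\log\frac{3+\sqrt5}2.$$
\end{cor}

\subsection{Theorem B: avoiding cancellation}

Suppose that the generators act by matrices of degree one in $t$. The coefficient of $t^n$ in an entry of a word of length $n$ is a sum over paths of indices. For the usual reflection representations, positivity prevents such a sum from vanishing over $\R$. Over $k$ one needs it to be non-zero in a finite residue field, where positivity is of no help.

We use a larger representation, with one basis vector for each clique. Its leading terms run a \emph{deterministic} automaton recognizing reduced words, so the relevant sum has a single term. The representation is built from any $2\times2$ involution, and this freedom has arithmetic applications.

\begin{ex}\label{ex:rotations}
Applying Proposition \ref{prop:norm} to the involution $\frac15\left(\begin{smallmatrix}3&4\\4&-3\end{smallmatrix}\right)$ and $k=\Q_5$ gives an embedding of $\pi_1\E$ in the group $\SO(11,\Z[1/5])$ of rational rotations. The least common denominator of the entries of the image of $\g$ is exactly $5^{|\g|}$.
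\end{ex}

\subsection{Further consequences}

Openness in Theorem A allows one to prescribe the behavior at the real place as well. Below, $|\g|$ is the word length given by (\ref{eq:pentagon}).

\begin{teoC}
Let $d\geq17$ and let $P$ be a finite set of primes. A dense subset of $\Hitchin(\E,d)$ consists of projectivizations of representations $\rho:\pi_1\E\to\GL(d,\Q)$ such that $\|\rho(\g)\|_p=p^{|\g|}$ for all $\g\in\pi_1\E$ and all $p\in P$.
\end{teoC}

These representations are discrete over $\R$ and, separately, over each $\Q_p$ with $p\in P$. If $P\neq\emptyset$, every non-trivial element has two eigenvalues whose ratio is not an algebraic integer.

Uniform lattices of many real simple groups contain surface groups, by Kahn--Markovic \cite{KM} and Kahn--Labourie--Mozes \cite{KLM}. We prove a $p$-adic statement of this type.

\begin{teoD}
Let $k$ be a finite extension of $\Q_p$, and let $q$ be a non-degenerate quadratic form over $k$ of odd dimension $\geq15$. Every lattice of $\SO(q,k)$ contains an undistorted fundamental group of a closed hyperbolic surface.
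\end{teoD}

Finally, Theorem A gives open sets of undistorted representations none of which is Anosov. In $\PSL(2,\C)$ this is impossible for free groups and surface groups, by Sullivan's stability theorem \cite{sullivan}. Bochi, Potrie and Sambarino \cite{BPS} ask whether stability implies the Anosov property in higher rank; see also \cite{potrie}. For general real simple Lie groups the answer is negative, already for the free group $F_2$.

\begin{teoE}
There is a non-empty open subset of $\hom(F_2,\SO_0(5,2))$ consisting of faithful, undistorted representations that are not Anosov for any proper parabolic subgroup.
\end{teoE}

We make no claim about deformations of these representations in $\SL(7,\R)$. Theorem E therefore does not decide the question for free subgroups of $\SL(d,\R)$, which is the setting of \cite{BPS}.

\subsection{Historical comments}

Degenerating Hitchin representations yields actions of surface groups on Euclidean buildings that are not locally finite, see Parreau \cite{parreau} and Burger--Iozzi--Parreau--Pozzetti \cite{BIPP}. Brody--Fisher--Mj--van Limbeek \cite{BFMvL} relate the locally finite problem, for products of rank one $p$-adic groups, to the Greenberg--Shalom question. The real analogue of Theorem \ref{teo:cubes} is the theorem of Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ} that cubulated hyperbolic groups admit Anosov representations.

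For a graph without edges, the representation of Section \ref{section:cliques} is the Boolean product of non-commutative probability, see Bo\.zejko \cite{bozejko} and Speicher--Woroudi \cite{SW}. Linear representations of graph products are also constructed in \cite{BN}. The automaton is the standard one for geodesics in a graph product, compare \cite{HM}. Proving faithfulness by clearing denominators and reducing modulo $p$ is the classical argument for free groups of rotations \cite{swier}. The point here is that the clique version of the Boolean product has this automaton as its leading term.

The closest work on stability is by Tsouvalas, who constructed robustly undistorted representations that are not limits of Anosov representations, for certain hyperbolic groups \cite{T1} and for virtually free groups \cite{T2}. Theorem A deals with closed surface groups, and Theorem E with a free group over $\R$.

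\section{Theorem B: the representation on cliques}\label{section:cliques}

Let $W$ be a right-angled Coxeter group with generating set $S$. Let $\lk(s)$ be the set of vertices adjacent to $s$, so that $s\notin\lk(s)$. A word in $S$ is \emph{reduced} if no shorter word represents the same element. We use Tits's criterion \cite[Theorem 3.4.2]{davis}: a word is reduced if and only if it has no subword $s\,u\,s$ in which all letters of $u$ lie in $\lk(s)$, the empty $u$ included.

Let $R$ be a commutative ring and let
$$A=\begin{pmatrix}a&b\\ c&a'\end{pmatrix}\in\GL(2,R)\quad\textrm{with}\quad A^2=1.$$
Let $V$ be the free $R$-module with a basis $(e_\sigma)$ indexed by the cliques.

\begin{defi}\label{defi:rep}
For $s\in S$ define $\rho_A(s)\in\GL(V)$ as follows. For each clique $\sigma\subset\lk(s)$ put
$$\rho_A(s)e_\sigma=a\,e_\sigma+c\,e_{\sigma\cup\{s\}},\qquad \rho_A(s)e_{\sigma\cup\{s\}}=b\,e_\sigma+a'e_{\sigma\cup\{s\}}.$$
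For each clique $\sigma\not\subset\lk(s)\cup\{s\}$ put $\rho_A(s)e_\sigma=e_\sigma$.
\end{defi}

\begin{lema}\label{lema:rep}
The map $\rho_A$ extends to a representation of $W$.
\end{lema}

\begin{proof}
Each $\rho_A(s)$ is a direct sum of copies of $A$ and of an identity matrix, so its square is $1$.

Let $s$ and $s'$ be adjacent. For a clique $\sigma$ disjoint from $\{s,s'\}$, let $V_\sigma$ be spanned by the $e_{\sigma'}$ with $\sigma'-\{s,s'\}=\sigma$. Then $V$ is the direct sum of the $V_\sigma$, and each summand is invariant under $\rho_A(s)$ and $\rho_A(s')$.

If $\sigma\not\subset\lk(s)$ then $\rho_A(s)$ is the identity on $V_\sigma$, and likewise for $s'$. In the remaining case $\sigma\cup\{s,s'\}$ is a clique. Then $V_\sigma$ has the basis
$$e_\sigma,\quad e_{\sigma\cup\{s\}},\quad e_{\sigma\cup\{s'\}},\quad e_{\sigma\cup\{s,s'\}},$$
which identifies it with $R^2\otimes R^2$ so that the two operators become $A\otimes1$ and $1\otimes A$. In every case they commute on $V_\sigma$.
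\end{proof}

Assume now that $R=k$ is a non-Archimedean local field. The ultrametric inequality gives $\|MN\|\leq\|M\|\,\|N\|$.

\begin{prop}\label{prop:norm}
If $\|A\|=|a|>1$, then $\|\rho_A(w)\|=|a|^{|w|}$ for every $w\in W$.
\end{prop}

\begin{proof}
The matrix $a^{-1}\rho_A(s)$ has entries in the valuation ring. Let $X_s$ be its reduction to the residue field, and let $\theta$ be the residue of $c/a$. It suffices to show that $X_{s_n}\cdots X_{s_1}\neq0$ for every reduced word $s_n\cdots s_1$.

Since $a^{-1}$ reduces to $0$, a clique $\sigma$ with $s\notin\sigma$ satisfies
$$X_se_\sigma=\begin{cases}e_\sigma+\theta\,e_{\sigma\cup\{s\}}&\textrm{if }\sigma\subset\lk(s),\\ 0&\textrm{otherwise.}\end{cases}$$
For each clique $\sigma$ put
$$v_\sigma=\sum_{\sigma'\subset\sigma}\theta^{\#\sigma'}e_{\sigma'},$$
with the convention $\theta^0=1$. This vector is non-zero, since its coefficient on $e_\emptyset$ is $1$. If $s\notin\sigma$ then
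\begin{equation}\label{eq:automaton}
X_sv_\sigma=\sum_{\sigma'\subset\sigma\cap\lk(s)}\theta^{\#\sigma'}\big(e_{\sigma'}+\theta\,e_{\sigma'\cup\{s\}}\big)=v_{\{s\}\cup(\sigma\cap\lk(s))}.
\end{equation}

Define cliques by $\sigma_0=\emptyset$ and $\sigma_j=\{s_j\}\cup(\sigma_{j-1}\cap\lk(s_j))$. By induction on $j$, each element of $\sigma_j$ is a letter $s_i$, with $i\leq j$, that is adjacent to all of $s_{i+1},\ldots,s_j$. Since the word is reduced, it follows that $s_{j+1}\notin\sigma_j$. Equation (\ref{eq:automaton}) thus applies at every step, and
$$X_{s_n}\cdots X_{s_1}v_\emptyset=v_{\sigma_n}\neq0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $R=\Z[t]$ and $\rho=\rho_A$, where
\begin{equation}\label{eq:At}
A=\begin{pmatrix}t&1-t\\1+t&-t\end{pmatrix}.
\end{equation}
This matrix has trace $0$ and determinant $-1$, so $A^2=1$. If $|\tau|>1$, its four entries at $t=\tau$ have absolute value $|\tau|$, and Proposition \ref{prop:norm} applies.
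\end{proof}

\begin{ex}\label{ex:pentagon}
In a $5$-cycle, $\lk(s)$ contains three cliques. For $W=W_5$ and the matrix (\ref{eq:At}), each $\rho(s)$ is thus the sum of three copies of $A$ and of a $5\times5$ identity matrix. Its determinant is $-1$.
\end{ex}

\section{Deformations and cube complexes}\label{section:open}

In this section $k$ is a non-Archimedean local field.

\subsection{Openness}

Let $\G$ act on a connected locally finite graph $Z$, freely on the vertices and with finitely many orbits. Fix a vertex $o$ and a real number $\kappa>1$.

\begin{defi}
A representation $\rho:\G\to\GL(d,k)$ is \emph{$\kappa$-isometric on $Z$} if there is a map $\phi$ from the vertices of $Z$ to $\GL(d,k)$ such that
$$\phi(\g x)=\rho(\g)\phi(x)\quad\textrm{and}\quad\|\phi(x)^{-1}\phi(y)\|=\kappa^{d_Z(x,y)}$$
for all $\g\in\G$ and all vertices $x,y$.
\end{defi}

For instance, let $\rho_\tau$ be given by Theorem B. Its restriction to a finite index subgroup of $W$ is $|\tau|$-isometric on the Cayley graph of $W$, with $\phi=\rho_\tau$, $o=1$ and $\phi(o)=1$.

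\begin{prop}\label{prop:open}
Let $\rho$ be $\kappa$-isometric on $Z$, with map $\phi$. Every representation $\eta$ close enough to $\rho$ satisfies
$$\|\phi(o)^{-1}\eta(\g)\phi(o)\|=\kappa^{d_Z(o,\g o)}\qquad\textrm{for all }\g\in\G.$$
\end{prop}

\begin{proof}
Choose representatives $x_1=o,x_2,\ldots,x_m$ of the orbits of vertices, and put $\phi_\eta(\g x_i)=\eta(\g)\phi(x_i)$. For an oriented edge $e=(x,y)$ put
$$M_\eta(e)=\phi_\eta(x)^{-1}\phi_\eta(y).$$
This matrix depends continuously on $\eta$, and depends on $e$ only through its orbit. Moreover $\|M_\rho(e)\|=\kappa$. There are finitely many orbits of edges, so for $\eta$ near $\rho$ we have
$$\|M_\eta(e)-M_\rho(e)\|<\kappa\qquad\textrm{for all }e.$$
In particular $\|M_\eta(e)\|=\kappa$.

Let $e_1,\ldots,e_n$ be a geodesic from $o$ to $\g o$. The difference between $M_\eta(e_1)\cdots M_\eta(e_n)$ and $M_\rho(e_1)\cdots M_\rho(e_n)$ is
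$$\sum_{j=1}^nM_\eta(e_1)\cdots M_\eta(e_{j-1})\big(M_\eta(e_j)-M_\rho(e_j)\big)M_\rho(e_{j+1})\cdots M_\rho(e_n).$$
Each term has norm $<\kappa^n$, and so does the sum, by the ultrametric inequality. The product for $\rho$ is $\phi(o)^{-1}\phi(\g o)$, which has norm $\kappa^n$. Hence the product for $\eta$, which is $\phi(o)^{-1}\eta(\g)\phi(o)$, has norm $\kappa^n$ too.
\end{proof}

\subsection{Proof of Theorem \ref{teo:cubes}}

We rely on the following result.

\begin{teo}[Agol \cite{agol}, Haglund--Wise \cite{HW}]\label{teo:special}
Let $\G$ be a hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $Z$. There are a torsion-free normal subgroup $\G'\subset\G$ of finite index, a finitely generated right-angled Artin group $\mathsf A$, an injective morphism $j_*:\G'\to\mathsf A$, and a $j_*$-equivariant isometric embedding $j$ of the $1$-skeleton of $Z$ in the standard Cayley graph of $\mathsf A$.
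\end{teo}

Form a graph with two vertices $x_0,x_1$ for each standard generator $x$ of $\mathsf A$, joining $x_i$ to $y_l$ whenever $x$ and $y$ are distinct commuting generators. Let $W$ be its Coxeter group. The rule $x\mapsto x_0x_1$ defines a morphism $\iota:\mathsf A\to W$.

This morphism doubles lengths. Indeed, suppose that the image of a geodesic word contained a subword $x_i\,u\,x_i$ with all letters of $u$ in $\lk(x_i)$. The two letters $x_i$ would come from letters $x^{\pm1}$ and $x^{\mp1}$ separated only by letters commuting with $x$. This cannot happen in a geodesic word, so the image is reduced by Tits's criterion.

Let $\rho^W$ be the representation of $W$ given by Theorem B. It is faithful, hence so is $\rho'=\rho^W\circ\iota\circ j_*$. The evaluation $\rho'_\tau$ is $|\tau|^2$-isometric on the $1$-skeleton of $Z$, with map $\phi'=\rho^W_\tau\circ\iota\circ j$.

Let $\rho$ be the representation of $\G$ induced from $\rho'$. It is faithful and has entries in $\Z[t]$. If $g_1,\ldots,g_r$ represent the cosets of $\G'$, then
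$$\rho(\g)=\bigoplus_i\rho'(g_i^{-1}\g g_i)\qquad\textrm{for }\g\in\G'.$$
The $g_i$ act on $Z$ by isometries, so $\rho_\tau|\G'$ is $|\tau|^2$-isometric with map $\phi(x)=\bigoplus_i\phi'(g_i^{-1}x)$. Proposition \ref{prop:open} gives the required estimate on $\G'$ for all $\eta$ near $\rho_\tau$. It extends to $\G$ because $\G'$ has finite index. The formula for $\lambda_1$ follows from $\lambda_1(M)=\lim_n\frac1n\log\|M^n\|$. \qed

\section{Theorem C: Hitchin representations at a finite place}

Write $\G=\pi_1\E$, and consider the $\Q$-variety $\mathcal R=\hom(\G,\GL_d)$.

\begin{teo}[Rapinchuk--Benyash-Krivetz--Chernousov \cite{RBC}]
The variety $\mathcal R$ is absolutely irreducible and rational over $\Q$.
\end{teo}

Let $\mathcal R^\circ\subset\mathcal R$ be the open set of representations whose only endomorphisms are the scalars. At such a point the product of commutators $\GL_d^{2g}\to\SL_d$ is a submersion (Goldman \cite{goldman}), so $\mathcal R^\circ$ is smooth. A smooth irreducible rational variety satisfies weak approximation \cite[Section 7.1]{PR}. Hence
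\begin{equation}\label{eq:wa}
\mathcal R^\circ(\Q)\ \textrm{ is dense in }\ \mathcal R^\circ(\R)\times\prod_{p\in P}\mathcal R^\circ(\Q_p).
\end{equation}
To use this we need our $p$-adic examples to meet $\mathcal R^\circ$.

\begin{lema}\label{lema:smooth}
If $d\geq17$, there is a non-empty open set $U_p\subset\mathcal R^\circ(\Q_p)$ such that $\|\eta(\g)\|_p=p^{|\g|}$ for all $\eta\in U_p$ and $\g\in\G$.
\end{lema}

\begin{proof}
Let $V=\Q_p^{11}$, with the action of $\G\subset W_5$ given by $\rho_{1/p}$, and put $m=d-11\geq6$. Since $\G$ surjects onto $F_2$, it has infinitely many non-isomorphic absolutely irreducible representations with values in $\GL(m,\Z_p)$. Choose one, $N$, that is not a composition factor of $V$.

The representation $V\oplus N$ is $p$-isometric on the Cayley graph of $W_5$. Indeed, take $\phi=\rho_{1/p}\oplus\phi_N$, where $\phi_N:W_5\to\GL(m,\Z_p)$ is any $\G$-equivariant map with $\phi_N(1)=1$. By Proposition \ref{prop:open}, it suffices to find points of $\mathcal R^\circ(\Q_p)$ arbitrarily close to $V\oplus N$. Any extension
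$$0\to V\to E\to N\to0$$
has conjugates converging to $V\oplus N$, obtained by scaling the off-diagonal block. So it suffices to find an extension whose endomorphisms are scalar.

Extend scalars to an algebraic closure of $\Q_p$; the module $N$ is still not a composition factor of $V$. For a subquotient $V'$ of $V$ put $H^i(V')=H^i(\G,\hom(N,V'))$. There are no non-zero equivariant maps between $N$ and $V'$ in either direction. Thus $H^0(V')=0$ and, by Poincar\'e duality, $H^2(V')=0$. The Euler characteristic gives
$$\dim H^1(V')=(2g-2)\,m\dim V'.$$

The invariant subspaces $V'\subset V$ of codimension $c\geq1$ form a variety of dimension at most $c(11-c)\leq10c$. For each of them, the image of $H^1(V')$ in $H^1(V)$ has codimension $(2g-2)mc\geq12c$. The union of all these images is therefore not Zariski dense. Choose a class $u\in H^1(V)$, defined over $\Q_p$, outside this union, and let $E$ be the corresponding extension.

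Let $T$ be an endomorphism of $E$. It preserves $V$ and acts on $N$ by a scalar. After subtracting this scalar we have $T(E)\subset V$. The endomorphism $z=T|V$ then extends to an equivariant map $E\to V$, which means that $z_*u=0$.

Factor $z$ as $V\to V/\ker z\hookrightarrow V$. The second arrow is injective on $H^1$, because $H^0$ vanishes on its cokernel. So $u$ maps to $0$ in $H^1(V/\ker z)$, and hence comes from $H^1(\ker z)$. By the choice of $u$ we get $\ker z=V$. Then $T$ factors through an equivariant map $N\to V$, and $T=0$.
\end{proof}

\begin{proof}[Proof of Theorem C]
A Hitchin representation lifts to a representation $\rho_0:\G\to\SL(d,\R)$, since Fuchsian ones do and the obstruction is locally constant. By Labourie \cite{labourie}, $\rho_0$ is irreducible and its non-trivial elements have $d$ distinct real eigenvalues. Its endomorphisms thus form a division algebra of simultaneously diagonalizable real matrices, so they are scalar. Hence $\rho_0\in\mathcal R^\circ(\R)$.

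By (\ref{eq:wa}) there are representations $\rho:\G\to\GL(d,\Q)$ that lie in $U_p$ for all $p\in P$ and are arbitrarily close to $\rho_0$ over $\R$. The Hitchin condition is open, so their projectivizations are Hitchin once they are close enough.
\end{proof}

\section{Theorem D: surface subgroups of $p$-adic lattices}

In view of (\ref{eq:pentagon}), Theorem D is the case $W=W_5$ of the following statement.

\begin{teo}
Let $W$ be a right-angled Coxeter group whose graph has $d$ cliques. Let $k$ be a finite extension of $\Q_p$ and let $q$ be a non-degenerate quadratic form over $k$, of odd dimension at least $\max(d+3,7)$. Every lattice $\Lambda\subset\SO(q,k)$ contains an undistorted copy of a finite index subgroup of $W$.
\end{teo}

\begin{proof}
The group $\SO(q)$ is adjoint of type $B_n$ and has $k$-rank at least $2$. Every form of it over a number field is the special orthogonal group of a quadratic form. Margulis's arithmeticity theorem \cite[Chapter IX]{margulis} therefore provides the following data:
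\begin{itemize}
\item[-] a totally real number field $F$ and a finite place $v$ with $F_v\cong k$;
\item[-] a totally positive definite form $q_0$ over $F$, with $\dim q_0=\dim q$;
\item[-] an isomorphism $\SO(q,k)\cong\SO(q_0,F_v)$ under which $\Lambda$ is commensurable with the stabilizer in $\SO(q_0,F)$ of an $R$-lattice.
\end{itemize}
Here $R\subset F$ is the ring of elements integral at all finite places other than $v$. The stabilizers of any two $R$-lattices are commensurable.

By weak approximation, choose a totally positive algebraic integer $D\in F$ such that $-D=\delta^2$ for some $\delta\in F_v$. In the field $L=F(\sqrt{-D})$ the place $v$ splits into two primes $\mathfrak P$ and $\overline{\mathfrak P}$. Let $\pi$ generate a non-trivial principal power of $\mathfrak P$. Then $\pi/\overline\pi$ has norm one and is a unit away from $v$, so some positive power
$$\zeta=a+b\sqrt{-D}$$
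of it lies in the order $R[\sqrt{-D}]$. The map $z\mapsto\zeta\overline z$ is an involution of $L$, with matrix
$$A=\begin{pmatrix}a&bD\\ b&-a\end{pmatrix}\in\GL(2,R).$$
It preserves the norm form $y_0^2+Dy_1^2$. By Definition \ref{defi:rep}, $\rho_A(W)\subset\GL(d,R)$ preserves the totally positive definite form
$$Q\Big(\sum_\sigma y_\sigma e_\sigma\Big)=\sum_\sigma D^{\#\sigma}y_\sigma^2.$$

In $F_v$ the numbers $a+b\delta$ and $a-b\delta$ are mutually inverse and are not units. Taking their sum and their difference gives $|a|=|b\delta|>1$. A diagonal change of basis over $F_v$, by the factors $\delta^{\#\sigma}$, conjugates $\rho_A$ to $\rho_{A'}$ with
$$A'=\begin{pmatrix}a&-b\delta\\ b\delta&-a\end{pmatrix}.$$
Proposition \ref{prop:norm} applies to $A'$. So $\rho_A$ is faithful, and undistorted over $F_v$.

It remains to embed $Q$ in $q_0$. At a real place both forms are positive definite. At a finite place, a non-degenerate form represents every non-degenerate form whose dimension is smaller by at least three \cite[63:21]{omeara}. By the Hasse--Minkowski theorem \cite[66:3]{omeara}, $q_0\cong Q\perp Q'$ over $F$ for some $Q'$.

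Extend $\rho_A$ by the identity on $Q'$. Its image preserves $q_0$ and an $R$-lattice, so a finite index subgroup of $W$ is mapped into $\Lambda$.
\end{proof}

\section{Theorem E: stability over the real numbers}

The example has two generators, each lying robustly on one wall of the Weyl chamber. The powers of the first one rotate a weight space, but only through a torus, and the orbits of this torus avoid all cancellations.

Let $V=\R e\oplus U\oplus\R f$, where $U=\R\oplus\C\oplus\C$ carries the form $-x^2+|z_1|^2+|z_2|^2$. The vectors $e,f$ are isotropic and orthogonal to $U$, with $\langle e,f\rangle=1$. The signature is $(5,2)$; put $G=\SO_0(V)$.

Let $\lambda_1\geq\lambda_2\geq0$ be the logarithms of the two largest moduli of eigenvalues of an element of $G$. The simple roots are $\lambda_1-\lambda_2$ and $\lambda_2$. If a representation is Anosov for a proper parabolic subgroup, then one of these roots is positive on all elements of infinite order (see \cite[Section 4.1]{PS}).

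We let $G$ act on $\Lambda^2V$, which carries the induced form $\langle\ ,\ \rangle$ and the Euclidean norm $|\ |$ coming from the coordinates above. Note that $|\langle x,y\rangle|\leq|x|\,|y|$.

\subsection{The first generator}

Let $T$ be the torus of rotations of $z_1$ and $z_2$. For $\mu>0$ and $r\in T$, let $a(\mu,r)\in G$ act by $\mu$ on $e$, by $r$ on $U$ and by $\mu^{-1}$ on $f$. Its operator norm on $\Lambda^2V$ is $\max(\mu,\mu^{-1})$.

Consider the isotropic vectors $u=(1,1,0)$ and $v=(1,0,1)$ of $U$. For all $r\in T$ one has $\langle ru,v\rangle=\langle rv,u\rangle=-1$, while $\langle ru,u\rangle$ and $\langle rv,v\rangle$ lie in $[-2,0]$. The bivectors
$$x_\pm=(e\pm u)\wedge(f\pm v)$$
represent isotropic planes. For signs $\eps,\eps'$, a $2\times2$ determinant gives
\begin{equation}\label{eq:pairing}
\langle a(\mu,r)x_\eps,x_{\eps'}\rangle=\eps\eps'(\mu+\mu^{-1})+\langle ru,u\rangle\langle rv,v\rangle-2.
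\end{equation}
In particular $\langle x_+,x_-\rangle=-4$.

Fix $a_0=a(3,r_0)$, where the angles of $r_0$ satisfy $0<\theta_1<\theta_2<\pi$.

\begin{lema}\label{lema:a}
There are $c\in(0,1)$, neighborhoods $N_\pm$ of $[x_\pm]$ in $\mathbb P(\Lambda^2V)$, and a neighborhood $\mathcal A$ of $a_0$ in $G$, such that every $a\in\mathcal A$ satisfies $\lambda_2(a)=0$ and
$$|\langle a^mx,x_\pm\rangle|\geq c\,|a^mx|,\qquad |a^mx|\geq c\,2^{|m|}|x|,$$
for all integers $m\neq0$ and all $[x]\in N_+\cup N_-$.
\end{lema}

\begin{proof}
The eigenvalues of $a_0$ are distinct, so the identity component of its centralizer is $\{a(\mu,r)\}$. The map $(h,\mu,r)\mapsto h\,a(\mu,r)h^{-1}$ is therefore a submersion at $(1,3,r_0)$. Every $a$ near $a_0$ thus equals $h\,a(\mu,r)h^{-1}$ with $h$ near $1$ and $\mu\geq2$. In particular $\lambda_2(a)=0$.

The last two terms of (\ref{eq:pairing}) have a sum in $[-2,2]$. Hence, for $m\neq0$,
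$$|\langle a(\mu^m,r^m)x_\eps,x_{\eps'}\rangle|\geq\mu^{|m|}+\mu^{-|m|}-2\geq\tfrac14\mu^{|m|}.$$
The operator $a(\mu^m,r^m)$ has norm $\mu^{|m|}$. So the inequality persists with $\frac18$ in place of $\frac14$, uniformly in $m,\mu,r$, when $x_\eps$ and $x_{\eps'}$ are moved slightly. Apply this to $h^{-1}x$ and $h^{-1}x_\pm$, for $x$ near $x_+$ or $x_-$. We get $|\langle a^mx,x_\pm\rangle|\geq\frac18\mu^{|m|}$, while $|a^mx|\leq2\mu^{|m|}|x|$. Both claims follow.
\end{proof}

\subsection{Proof of Theorem E}

Consider the compact sets
$$K_\pm=\{[x]\in\mathbb P(\Lambda^2V):|\langle x,x_\mp\rangle|\geq c|x|\}.$$
Since $\langle x_+,x_-\rangle\neq0$, we can shrink $c$ and $N_\pm$ so that $N_\pm\subset K_\pm$. By Lemma \ref{lema:a}, $a^m(N_+\cup N_-)\subset K_+\cap K_-$ for $a\in\mathcal A$ and $m\neq0$.

The planes $x_+$ and $x_-$ are isotropic and in duality. For $\ell>1$, let $b_\ell\in G$ act on $x_+$ by $\ell\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in a fixed basis, on $x_-$ by the dual inverse, and trivially on their orthogonal complement. As $\ell\to\infty$, the operators $\ell^{-2}b_\ell^{\pm1}$ on $\Lambda^2V$ converge to
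$$x\mapsto\frac{\langle x,x_\mp\rangle}{\langle x_+,x_-\rangle}\,x_\pm.$$
For large $\ell$, the element $b=b_\ell$ thus has the following properties:
\begin{itemize}
\item[-] $b^{\pm1}$ maps $K_\pm$ into the interior of $N_\pm$;
\item[-] $|b^{\pm1}x|>(2/c)|x|$ for all $[x]\in K_\pm$;
\item[-] the eigenvalues of $b$ on $V$ of largest modulus are two simple, non-real, conjugate numbers.
\end{itemize}
These conditions are open, so they hold on a neighborhood $\mathcal B$ of $b_\ell$. The last one gives $\lambda_1(b)=\lambda_2(b)$.

Let $(a,b)\in\mathcal A\times\mathcal B$, and let $w$ be a reduced word of length $n\geq1$ in $a^{\pm1},b^{\pm1}$. Take $x=x_-$ if the rightmost letter of $w$ is $b^{-1}$, and $x=x_+$ otherwise. Apply the syllables of $w$ to $x$ from right to left.

A syllable $b^m$ is applied to a point of $K_{\mathrm{sign}(m)}$. It sends this point into $N_+\cup N_-$ and multiplies the norm by at least $2^{|m|}/c$. A syllable $a^m$ is applied to a point of $N_+\cup N_-$. It sends this point into $K_+\cap K_-$ and multiplies the norm by at least $c\,2^{|m|}$. The two kinds of syllables alternate, so
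$$|wx|\geq c\,2^n|x|.$$

Every pair in $\mathcal A\times\mathcal B$ therefore defines an undistorted representation of $F_2$, which is faithful since $F_2$ is torsion-free. The root $\lambda_2$ vanishes on $a$ and the root $\lambda_1-\lambda_2$ vanishes on $b$, so the representation is not Anosov. \qed

\end{document}
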